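\documentclass[11pt]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\fvs}{\operatorname{fvs}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Testing Directed Acyclicity via Collisions of Forward Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bender and Ron introduced the problem of testing whether a bounded-degree digraph is acyclic. Their lower bound has been strengthened several times, but no tester with $o(n)$ queries was known. For every fixed outdegree bound $d$ and proximity parameter $\eps$, we give a tester using
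\[
 O_{d,\eps}(n^{1-c})\quad\text{queries},\qquad
 c=\left(\frac{\eps}{8\ln(d+1)}\right)^{O(1)}.
\]
The tester has one-sided error: on a digraph $\eps$-far from acyclic, it finds a directed cycle with probability at least $2/3$. It queries only out-neighbors and needs no bound on the indegrees.

We start further walks from a sampled midpoint and let them collide with walks of twice the length from the original start. This filters out the endpoints that dominate the collision probability. The filtered distributions are so spread out that a depth-first search can predict its dead ends from pairwise collisions, with sublinearly many mistakes. The search either closes a cycle or ranks the vertices. Rounding the ranks gives a subgraph that is still far from acyclic and whose balls grow at a smaller exponential rate. After a constant number of rounds, cycles can be found inside small balls.
\end{abstract}

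\section{Introduction}\label{sec:intro}

Take a sparse random digraph on blue vertices and a deep layered acyclic digraph on red vertices, and send half the edges leaving each blue vertex into the red part. A constant fraction of the edges must be deleted to destroy all blue cycles. A random walk nevertheless enters the red part after a few steps and never comes back, and the two colors look alike locally. Examples of this kind go back to Bender and Ron~\cite{BR02}; see~\cite{CRSS20}. How many queries are needed to find a cycle in an arbitrary digraph that is far from acyclic?

All digraphs in this paper have vertex set $V=[n]$ and no loops. The input $G$ has maximum outdegree at most $d$. On a query $(v,i)\in V\times[d]$, the oracle gives the head of the $i$th edge leaving $v$, or reports that there is no such edge. This is the \emph{unidirectional} bounded-degree model. The digraph is \emph{$\eps$-far from acyclic} if at least $\eps dn$ edges must be deleted to destroy every directed cycle. A tester must distinguish acyclic inputs from $\eps$-far inputs with probability at least $2/3$. It is \emph{one-sided} if it never rejects an acyclic input.

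Bender and Ron proved that $\Omega(n^{1/3})$ queries are necessary, and their construction gives $\Omega(\sqrt n)$ for one-sided testers. Determining the complexity is Problem~41 in the list of open problems in sublinear algorithms~\cite{Sub41}. Chen, Randolph, Servedio, and Sun~\cite{CRSS20} raised the one-sided bound to $\widetilde\Omega(n^{5/9})$, and a preprint of Yoshida~\cite{Yos26a} states the bound $\widetilde\Omega(n^{2/3})$. Most recently, Czumaj, Peng, and Wang~\cite{CPW26} give near-linear lower bounds and note that no sublinear tester is known.

The difficulty is that a collision between two forward walks does not close a directed cycle. A walk has to return to its own past, and to do so it must avoid the vertices from which no return is possible. Depth-first search learns these vertices one at a time. A sublinear search must learn many of them at once. Collisions suggest a way to do this: if the walks from $v$ often meet the walks from known dead ends, then $v$ may be a dead end too. But a few heavy endpoints can account for most collisions, and they say nothing about the rest of the region reachable from $v$.

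Melissaris~\cite{Mel26} meets a similar obstacle when testing whether the components of an undirected graph are expanders. That tester compares pairwise collisions at two walk lengths and launches further walks from collision locations, in order to control the heavy endpoints. Once these are set aside, the sum of the collision probabilities bounds a trace, and so limits the number of large eigenvalues. We carry this plan over to directed walks. The further walks now serve as a filter, and an online form of the trace bound limits the number of dead ends that the search must discover directly.

\subsection{Our results}

Write $\fvs(G)$ for the minimum number of vertices whose deletion makes $G$ acyclic. Deleting the edges that leave these vertices has the same effect. Hence an $\eps$-far digraph satisfies $\fvs(G)\ge\eps n$, and this weaker condition is all we use.

\begin{theorem}\label{thm:main}
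Fix an integer $d\ge1$ and $0<\eps\le1$, and put $c=\bigl(\eps/(8\ln(d+1))\bigr)^{A}$, where $A$ is a sufficiently large absolute constant. There is a randomized algorithm that makes $O_{d,\eps}(n^{1-c})$ out-neighbor queries to an $n$-vertex digraph $G$ of maximum outdegree at most $d$, and either outputs a directed cycle of $G$ or accepts. If $\fvs(G)\ge\eps n$, it outputs a cycle with probability at least $2/3$.

In particular, acyclicity has a one-sided tester with $O_{d,\eps}(n^{1-c})$ queries in the unidirectional bounded-degree model.
\end{theorem}

To our knowledge, no $o(n)$ bound was known even with two-sided error, bounded indegrees, and queries to in-neighbors. The theorem covers all these variants. It also shows that the exponent in a lower bound can approach one only as $d$ grows or $\eps$ shrinks. We have not optimized the constants; the proof allows $A=16000$.

\subsection{Further related work}

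For dense digraphs, Bender and Ron~\cite{BR02} test acyclicity with $\widetilde O(1/\eps^2)$ queries. Their analysis repeatedly removes vertices with few remaining out-neighbors. Our search simulates such a removal process on a weighted power of the input. Czumaj, Peng, and Sohler~\cite{CPS16} turn constant-query testers with access to both edge directions into sublinear unidirectional testers. Acyclicity has no constant-query tester to which this could be applied.

Yoshida gives sublinear testers for 2SAT~\cite{Yos26b} and for all finite constraint templates of bounded width~\cite{Yos26c}. Acyclicity is satisfiability of constraints $x<y$ over an infinite domain, so it lies outside those results. The latter tester also searches backward along implications. Like that tester, ours stacks a constant number of local oracles whose exponents grow geometrically.

Collision counts for random walks go back to Goldreich and Ron~\cite{GR00}, and Chiplunkar et al.~\cite{CKKMP18} use them to estimate inner products between walks from different starts. Our proof borrows several other standard ideas. The mistake bound is the perceptron argument~\cite{Nov62}. Moving targets are handled by the dyadic decomposition familiar from continual counting~\cite{DNPR10,CSS11}. Reuse of samples is justified by compression~\cite{LW86}, and Lemma~\ref{lem:probes} uses a greedy fingerprint in the style of Kleitman and Winston~\cite{KW82}. The rounding combines recursive bisection of ordered terminals~\cite{EJTT14} with geometric radii~\cite{LS93}, and its analysis resembles the sparse vector technique~\cite{DNRRV09}. The last step is ball growing~\cite{Awe85}. We prove each of these in the form we need.

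\section{Techniques and proof overview}\label{sec:overview}

Write $B_s(v)$ for the set of vertices reachable from $v$ in at most $s$ steps. The algorithm maintains local access to a subgraph $H$ of $G$ in which every such ball has at most $D$ vertices. Here $s=\Theta(\log n)$ and $D$ is a small power of $n$. We measure progress by the growth rate $(\ln D)/s$, which is initially $\ln(d+1)$. A round either finds a cycle or lowers this rate by a constant factor, while decreasing $\fvs(H)$ by only $o(n)$. Once the rate is at most $\eps/8$, many balls contain a whole cycle.

Within a round we use a threshold $\theta$, a batch size $C$, and a ball size $R$. The numbers $1/\theta\ll C\ll R$ are fixed powers of $D$, and $r$ is a radius at which balls have at most $R$ vertices.

\subsection{Two walk lengths and further walks from a midpoint}

We need a way to sample from $B_{2r}(v)$ that has small collision probability and still covers nearly the whole ball. One could draw $C$ endpoints and discard any later sample that is among them. This lowers the collision probability to about $1/C$ at a cost of $C$ walks. As we will see, the search then needs about $n/C$ steps, so nothing is gained.

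Further walks give a quadratic improvement. Walk $r$ steps from $v$ to a midpoint $z$, and run $C$ walks of length $r$ from $z$. Let $Y$ be their set of endpoints. Then run $C$ walks of length $2r$ from $v$, and discard all of $Y$ if one of them ends in $Y$. If $p$ is the endpoint distribution of the longer walks, then $Y$ survives with probability $(1-p(Y))^C$. Thus a surviving batch has total $p$-mass about $1/C$ at most, shared among its $C$ walks. The resulting subprobability vector $a_v$ satisfies $\|a_v\|_2^2\le1/C^2$. Few midpoints are likely to be discarded, provided that we first remove the vertices reached from unusually many starts. Section~\ref{sec:sampler} proves these claims.

\subsection{A depth-first search that predicts dead ends}

Start with $W=V$ and repeatedly remove any vertex $v$ with $a_v(W)=O(\theta)$. If this removes everything, the order of removal is close to a reverse topological order at distance $2r$. Otherwise a walk can continue inside $W$ until it meets itself. We cannot run this process directly, because membership in $W$ may depend on a very long chain of earlier removals.

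The matrix with rows $a_v$ has squared Frobenius norm at most $n/C^2$, so at most $n/(\theta C)^2$ of its singular values exceed $\theta$. The function $v\mapsto a_v(W)$ therefore has few degrees of freedom at accuracy $\theta$, and we can learn it. Whenever the prediction at a vertex is wrong, we store some signed samples from that vertex. The prediction at any other vertex is a weighted count of the collisions between its own samples and the stored ones. It involves no recursion. Vertices are removed when their prediction is small.

Mistakes come from two sources. A fixed random set of vertices detects removals that would be premature. A depth-first search inside $W$ detects vertices that should have been removed. The perceptron argument bounds the number of mistakes by $n/C^{\alpha}$ for a constant $\alpha>3/2$. The whole evolution of $W$ then has a short description. Such an evolution cannot keep the search away from its own past for much longer, so the search soon closes a cycle or stops. Each step costs less than $C^{\alpha}$ walks with our parameters. This is the content of Section~\ref{sec:search}.

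\subsection{Smaller balls and the query bound}

If the search stops, the removal times give ranks such that, for most $v$, only $O(\theta R^2)$ vertices of $B_{2r}(v)$ have rank at least that of $v$. Many single edges may still point upward in rank. We correct this by measuring the distance from each vertex to a sparse random set of vertices of high rank. Along an edge, this distance drops by at most one. A randomized binary search turns these distances into labels that never increase along an edge, after $o(n)$ vertices are deleted. Edges between different labels then lie on no cycle and can be dropped. In what remains, balls of radius nearly $2r$ have size $\widetilde O(\theta R^2)$.

Each round costs $O(n/D)$ queries and replaces $D$ by a fixed power of $D$. There are $O(\log(8\ln(d+1)/\eps))$ rounds, and the last value of $D$ must stay well below $n$. This determines the first value, and with it the exponent in Theorem~\ref{thm:main}.

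\section{Preliminaries}\label{sec:prelim}

Unless marked otherwise, balls and distances refer to the current subgraph $H$. For a vector $a$ and a set $W$, put $a(W)=\sum_{y\in W}a(y)$.

\subsection{Ball oracles and rounds}

Let $s\ge1$ and $D\ge2$ be integers. An \emph{$(s,D)$-oracle} for a spanning subgraph $H$ of $G$ has two properties. First, $|B_s(v)|\le D$ for every $v$. Second, a \emph{ball query} at $v$ returns $B_s(v)$, together with a shortest path in $H$ from $v$ to each of its vertices, using at most $D^3$ queries to $G$. A ball query reveals the out-neighbors of $v$ in $H$. Moreover $|B_{ks}(v)|\le D^k$, so $D^k$ ball queries reveal $B_{ks}(v)$ and all edges leaving its vertices.

In Sections~\ref{sec:sampler}--\ref{sec:rounding} we are given an $(s,D)$-oracle with
\begin{equation}\label{eq:range}
 n^{\gamma}\le D\le n^{1/16000},\qquad s\ge\gamma\ln n,
\end{equation}
where $\gamma>0$ is fixed and $n$ is sufficiently large. We put
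\[
 K=D^4,\qquad\theta=1/K,\qquad C=K^{110},\qquad R=K^{250}=D^{1000},\qquad r=1000s,
\]
and $L=\lceil\log_2n\rceil+1$. Every fixed power of $L$ is $o(D)$. Also $|B_r(v)|\le R$ and $|B_{2r}(v)|\le R^2\le n^{1/8}$. Those three sections prove the following statement.

\begin{proposition}[One round]\label{prop:round}
Given an $(s,D)$-oracle for $H$ satisfying Eq.~\eqref{eq:range}, an algorithm making $O(n/D)$ queries to $G$ achieves one of the following with probability $1-o(1)$. It finds a directed cycle, or it constructs a $(1998s,D^{1997})$-oracle for a subgraph $H'\subseteq H$ with $\fvs(H')\ge\fvs(H)-o(n)$.
\end{proposition}

Several random objects below are attached to every vertex. In the analysis they are all drawn in advance. The algorithm generates each one when it is first needed and then stores it. Thus $H'$ is a fixed digraph that does not depend on the later ball queries.

\subsection{Concentration for adaptive sums}

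We use Hoeffding's inequality and the following variant of Freedman's inequality~\cite{Fre75}.

\begin{lemma}[Adaptive sums]\label{lem:adaptive}
Let $(\xi_j)$ be a finite adapted sequence with $0\le\xi_j\le\beta$ and $\sum_j\xi_j\le M$ always. Let $\mu_j$ be the expectation of $\xi_j$ given the past, and let $c_j\in[-1,1]$ be determined by the past. For $0<\lambda\le M/\beta$, with probability at least $1-3e^{-\lambda}$,
\[
 \Bigl|\sum_jc_j(\xi_j-\mu_j)\Bigr|\le5\sqrt{\beta M\lambda}.
\]
\end{lemma}

\begin{proof}
Rescale so that $\beta=1$. Since $e^{-x}\le1-x/2$ on $[0,1]$, the partial products of $\exp(\mu_j/2-\xi_j)$ form a supermartingale. By Markov's inequality, $\sum_j\mu_j\le2M+2\lambda\le4M$ except with probability $e^{-\lambda}$. Since $e^x\le1+x+x^2$ on $[-1,1]$ and the conditional variance of $\xi_j$ is at most $\mu_j$, the partial products of $\exp(\alpha c_j(\xi_j-\mu_j)-\alpha^2\mu_j)$ form a supermartingale whenever $|\alpha|\le1$. Apply Markov's inequality with $\alpha=\pm\sqrt{\lambda/M}$. Outside the three failure events, the sum has absolute value at most $4M|\alpha|+\lambda/|\alpha|=5\sqrt{M\lambda}$.
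\end{proof}

\section{The sampler}\label{sec:sampler}

Put $P(u,v)=1/D$ for $v\in B_s(u)$ and $P(u,v)=0$ otherwise. A step of $P$ costs one ball query. The missing mass of each row goes to an absorbing symbol $\bot$, which is not a vertex and never counts as a collision. Put $Q=P^{1000}$. Then $Q(u,z)\ge1/R$ for $z\in B_r(u)$, and $Q(u,z)=0$ otherwise.

As preprocessing, run $\lceil3n\ln n/K^2\rceil$ walks according to $Q$ and equally many according to $Q^2$, each from an independent uniform start. Let $X$ be the set of vertices at which they end. This costs $O(nL/K^2)$ ball queries, and $|X|=o(n)$. A \emph{batch} from $v$ is then generated as follows.
\begin{enumerate}
\item Draw a midpoint $z\sim Q(v,\cdot)$. If $z=\bot$, return the empty set.
\item Draw $y_1,\ldots,y_C\sim Q(z,\cdot)$ independently. Let $Y$ be the set of vertices outside $X\cup\{v\}$ that occur among them.
\item Draw $y'_1,\ldots,y'_C\sim Q^2(v,\cdot)$ independently. Return the empty set if one of them lies in $Y$, and return $Y$ otherwise.
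\end{enumerate}
A batch has at most $C$ vertices and costs $O(C)$ ball queries. Each of its vertices comes with a directed walk of positive length from $v$. Define
\[
 a_v(y)=\frac1C\Pr[\text{a batch from $v$ contains $y$}].
\]
Then $\|a_v\|_1\le1$, and $a_v$ is supported on $B_{2r}(v)\setminus(X\cup\{v\})$. A \emph{sample} from $v$ is obtained by padding a batch to length $C$ with copies of $\bot$ and choosing a uniform entry. It equals $y\in V$ with probability $a_v(y)$.

\begin{lemma}[Filtered walks]\label{lem:sampler}
With probability $1-o(1)$ over $X$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\|a_v\|_2\le1/C$ for every $v$.
\item $\sum_va_v(y)\le K^2$ for every $y$.
\item For every $v$, all but at most $R^2/K$ vertices $y\in B_{2r}(v)\setminus X$ satisfy $a_v(y)\ge1/(2R^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex whose column sum in $Q$ or $Q^2$ exceeds $K^2$ is missing from $X$ with probability at most $n^{-3}$. Assume that all such vertices lie in $X$.

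Fix $v$ and put $p=Q^2(v,\cdot)$. Each $y_i$ equals a vertex $y$ with probability $p(y)$, so $a_v\le p$. This proves (ii). It also gives
\[
 \|a_v\|_2^2\le\ip{a_v}{p}
 =\frac1C\,\E\bigl[p(Y)(1-p(Y))^C\bigr]\le\frac1{C^2},
\]
where $Y=\emptyset$ if $z=\bot$, and we used $xe^{-Cx}\le1/C$. This proves (i).

Call a vertex $z$ \emph{heavy} if $\sum_{y\notin X}Q(z,y)p(y)>1/(4C^2)$. The sum of the left side over all $z$ is at most $K^2$, so there are at most $4C^2K^2$ heavy vertices. For each $y\in B_{2r}(v)\setminus X$, fix $z\in B_r(v)$ with $y\in B_r(z)$. Exclude $y$ if $z$ is heavy, if $Q(z,y)>1/(8C)$, if $p(y)>1/(8C)$, or if $y=v$. The number of excluded vertices is at most
\[
 4C^2K^2R+8CR+8C+1=O(K^{222}R)\le R^2/K.
\]
Suppose $y$ is not excluded. Condition on the midpoint being $z$ and on $y_i=y$, an event of probability at least $1/R^2$. Another $y_{i'}$ equals $y$ with probability at most $1/8$. Some $y'_j$ equals $y$ with probability at most $1/8$. Some $y_{i'}$ with $i'\ne i$ coincides with some $y'_j$ outside $X$ with probability at most $1/4$. With probability at least $1/2$, therefore, the batch contains $y$ and $i$ is the only index with $y_i=y$. These events are disjoint for the $C$ values of $i$, which proves (iii).
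\end{proof}

From now on we fix $X$ for which the lemma holds. By Cauchy--Schwarz, part (i) implies
\begin{equation}\label{eq:spread}
 a_v(W)\le\sqrt{|W|}/C\qquad(v\in V,\ W\subseteq V).
\end{equation}

\section{A cycle or a ranking from collisions}\label{sec:search}

This section uses the parameters
\[
 w=K^3,\quad M=K^{14},\quad m=K^{60},\quad b=K^{70},\quad
 \eta=wbC=K^{183},\quad U=\lceil n/K^{181}\rceil.
\]
Here $U$ will bound the number of mistakes, and $b$ batches are stored after each mistake. Stored vertices have weight $w$, and no vertex is stored more than $M$ times. A prediction uses $m$ samples.

\begin{proposition}[Cycle or ranking]\label{prop:search}
An algorithm using $O(n/(KC))$ batches achieves one of the following with probability $1-o(1)$. It finds a directed cycle, or it defines $f:V\to\{2,\ldots,n\}$ such that all but $O(n/K)$ vertices $v$ satisfy
\begin{equation}\label{eq:ranking}
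 a_v(\{y:f(y)\ge f(v)\})\le15\theta.
\end{equation}
Afterward, each value of $f$ can be computed using at most $m$ batches.
\end{proposition}

\subsection{The predictions and the search}

For every vertex $v$, independently draw a list $\Lambda_v$ of $m$ samples from $v$ and a sequence $\mathcal Y_v$ of $b$ batches from $v$. Also draw $K^2U$ independent uniform vertices, and call their set $S$.

The algorithm runs in phases $t=1,2,\ldots$. A completed phase ends with an \emph{update} at a vertex $v_t$ with a sign $\sigma_t\in\{-1,1\}$. The update reads the batches of $\mathcal Y_{v_t}$ in order. From each batch it \emph{records} every vertex that has so far been recorded fewer than $M$ times, counting all updates. A vertex recorded $M$ times is \emph{full}. Let $h_t(y)$ be the number of times that update $t$ records $y$, and let $Z_t$ be the set of full vertices at the start of phase $t$.

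A dyadic interval is a subset of $\{0,\ldots,2^{L-1}-1\}$ of the form $\{i2^j,\ldots,(i+1)2^j-1\}$. Each integer lies in at most $L$ of them. For $1\le t\le U$, fix a partition $\mathcal D_t$ of $\{t,\ldots,2^{L-1}-1\}$ into at most $L$ dyadic intervals, and put $\kappa(t,i)=|\mathcal D_t\cap\mathcal D_i|$. The table and the prediction in phase $t$ are
\[
 x_t(y)=w\sum_{i<t}\sigma_i\kappa(t,i)h_i(y),\qquad
 F_t(v)=\frac1m\sum_{\substack{y\in\Lambda_v\\ y\in V\setminus Z_t}}x_t(y),
\]
where entries of $\Lambda_v$ are counted with multiplicity. Note that $\|x_t\|_\infty\le LwM=LK^{17}$. Call $v$ \emph{crowded} in phase $t$ if more than a $K^{-12}$ fraction of the entries of $\Lambda_v$ lie in $Z_t$.

The algorithm implicitly maintains sets $V=W_0\supseteq W_1^-\supseteq W_1\supseteq W_2^-\supseteq\cdots$. Membership of a vertex $y$ in any of them will be determined by $\Lambda_y$ and the stored data. To \emph{estimate} $a_v(W)$ for such a set, we draw $K^3$ fresh samples from $v$ and take the fraction lying in $W$. The algorithm also keeps a stack, which is initially empty and persists between phases. No vertex of $S$ is initially \emph{cleared}. Phase $t$ is as follows.
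\begin{enumerate}
\item Obtain $W_t^-$ from $W_{t-1}$ by removing all vertices crowded in phase $t$ and, if $t>1$, the vertex $v_{t-1}$.
\item Examine in turn each uncleared $v\in S\cap W_t^-$ with $F_t(v)<8\theta$, and estimate $a_v(W_t^-)$. If the estimate is at most $14\theta$, clear $v$ permanently. Otherwise set $W_t=W_t^-$ and $(v_t,\sigma_t)=(v,+1)$, and go to step~4. If all examined vertices are cleared, set
\[
 W_t=\{v\in W_t^-:F_t(v)\ge8\theta\}.
\]
\item Repeat the following. If the stack is empty, push a vertex of $S\cap W_t$, or \emph{halt} if there is none. Let $u$ be the top vertex and estimate $a_u(W_t)$.
\begin{enumerate}
\item If the estimate is at least $2\theta$, make a \emph{probe}: draw a fresh sample $z$ from $u$. If $z$ is on the stack, output a cycle and stop. Otherwise push $z$ if $z\in W_t$.
\item If the estimate is less than $2\theta$, pop $u$. If $u\in W_t$, set $(v_t,\sigma_t)=(u,-1)$ and go to step~4.
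\end{enumerate}
\item Perform the update at $v_t$ and begin phase $t+1$.
\end{enumerate}
The algorithm \emph{aborts} if it completes $U$ updates, or completes $K^2U$ probes without finding a cycle.

Each stack vertex except the bottom one was sampled from the vertex below it. A probe that lands on the stack therefore closes a known directed walk of positive length, from which we extract a cycle. Updates occur only at vertices of $W_t$, which are removed in the next phase, so the vertices $v_t$ are distinct. Similarly, a popped vertex is outside the current set $W_t$ at every later iteration of step~3. Consequently no vertex is pushed twice, and during step~3,
\begin{equation}\label{eq:stack}
 \text{every vertex of $W_t$ that has ever been pushed is on the stack.}
\end{equation}

Step~2 makes at most $|S|+U$ estimates in total. Each estimate in step~3 is followed by a probe or a pop, and there are at most $|S|+K^2U$ pushes. Thus there are $O(K^2U)$ estimates, each costing $O(K^3m)=O(K^{63})$ batches. The lists of the vertices in $S$ and of the probed vertices cost $O(K^2Um)$ batches, and the updates cost at most $bU$. The total is
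\begin{equation}\label{eq:batches}
 O(K^{70}U)=O(n/(KC))
\end{equation}
on every execution. Given the lists and the past, an estimate has error greater than $\theta$ with probability at most $2e^{-2K}$. Hence, with probability $1-o(1)$, all estimates are \emph{accurate}, meaning that their errors are at most $\theta$.

\subsection{Reusing the lists}

The updates depend on the lists, so concentration for the lists needs an argument. A \emph{history} is a sequence $(v_i,\sigma_i)_{i\le\ell}$ with $\ell\le U$ and distinct vertices. There are at most $(2n+1)^U\le n^{2U}$ histories. The phases of a history are $1,\ldots,\min\{\ell+1,U\}$.

Once all the $\mathcal Y_v$ are fixed, a history determines $x_t$ and $Z_t$ in its phases. Once the lists are also fixed, it determines $W_t^-$ and $W_t$: we take $W_t=W_t^-$ if $\sigma_t=+1$, and use the displayed rule of step~2 if $\sigma_t=-1$ or $t=\ell+1$. For the history of an execution, these are the objects that the execution uses.

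Call $v$ \emph{faulty} for a history if, in one of its phases,
\[
 \bigl|F_t(v)-\ip{a_v\indic_{V\setminus Z_t}}{x_t}\bigr|>\theta,
\]
or the fraction of $\Lambda_v$ in $Z_t$ differs from $a_v(Z_t)$ by more than $K^{-12}/2$.

\begin{lemma}[Few faulty lists]\label{lem:faulty}
With probability $1-o(1)$, every history has at most $U/K^{20}$ faulty vertices.
\end{lemma}

\begin{proof}
Fix all the $\mathcal Y_v$ and a history. The vertices are now faulty independently. By Hoeffding's inequality, each is faulty with probability at most
\[
 2U\exp\bigl(-K^{24}/(2L^2)\bigr)+2U\exp(-K^{36}/2)\le\exp(-K^{23}).
\]
More than $U/K^{20}$ are faulty with probability at most $(ne^{-K^{23}})^{U/K^{20}}\le e^{-K^3U/2}$. Take a union bound over the $n^{2U}$ histories.
\end{proof}

\subsection{The number of updates}

We compare the sparse table with a dense table that appears only in the analysis. Let $Z_{t,j}$ be the set of full vertices just before the $j$th batch of update $t$, and put
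\[
 \phi_t=\frac1b\sum_{j=1}^ba_{v_t}\indic_{V\setminus Z_{t,j}},\qquad
 \bar x_t=\eta\sum_{i<t}\sigma_i\kappa(t,i)\phi_i.
\]

\begin{lemma}[The sparse table is accurate on every row]\label{lem:table}
With probability $1-o(1)$, every phase $t$ of the execution and every vertex $u$ satisfy
\[
 \|x_t-\bar x_t\|_\infty=O(L^2K^{10}),\qquad
 |\ip{a_u}{x_t-\bar x_t}|=O(L^2K^{-17}).
\]
In particular, $\|\bar x_t\|_\infty\le2LK^{17}$.
\end{lemma}

\begin{proof}
Fix $t\le U$, and let $e$ be a coordinate vector or one of the vectors $a_u$. List the batches read by updates $i<t$ in order. For each batch, let $\xi$ be the $e$-mass of the vertices recorded from it. Pad this sequence with zeros if the execution ends early.

The sequence $\mathcal Y_{v_i}$ is first read in update $i$. Thus, for its $j$th batch, the expectation of $\xi$ given the past is $\mu=C\ip{e}{a_{v_i}\indic_{V\setminus Z_{i,j}}}$. Since $\eta=wbC$,
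\[
 \ip{e}{x_t-\bar x_t}=wL\sum_{\text{batches}}\frac{\sigma_i\kappa(t,i)}L\,(\xi-\mu).
\]
The coefficient of each batch lies in $[-1,1]$ and is known before the batch is read. No vertex is recorded more than $M$ times, so $\sum\xi\le M$. Moreover $\xi\le\beta$, where $\beta=1$ for a coordinate vector and $\beta=C^{-1/2}=K^{-55}$ for $e=a_u$, by Eq.~\eqref{eq:spread}. Lemma~\ref{lem:adaptive} with $\lambda=3\ln n$ bounds the inner product by $O(L^2K^{10}\sqrt\beta)$, except with probability $3n^{-3}$. There are at most $2n^2$ pairs $(t,e)$.
\end{proof}

\begin{lemma}[Mistake bound]\label{lem:updates}
With probability $1-o(1)$, the algorithm completes fewer than $U$ updates.
\end{lemma}

\begin{proof}
Assume that the estimates are accurate and that the conclusions of Lemmas~\ref{lem:faulty} and~\ref{lem:table} hold. Suppose that $U$ updates are completed, and put
\[
 \Gamma_t=\sigma_t\ip{\phi_t}{\indic_{W_t}-\bar x_t}.
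\]
We derive contradictory bounds on $\sum_t\Gamma_t$.

Write $a=a_{v_t}$ and $\tilde a=a\indic_{V\setminus Z_t}$. A positive update has $F_t(v_t)<8\theta$ and $a(W_t)>13\theta$. A negative update has $F_t(v_t)\ge8\theta$ and $a(W_t)<3\theta$. In both cases,
\[
 \sigma_t\bigl(a(W_t)-F_t(v_t)\bigr)\ge5\theta.
\]
Suppose that $v_t$ is not faulty. It lies in $W_t^-$ and so is not crowded, which gives $a(Z_t)\le2K^{-12}$. At most $bC$ vertices become full during one update, so Eq.~\eqref{eq:spread} gives $\|\tilde a-\phi_t\|_1\le\sqrt{b/C}=K^{-20}$. It follows that $|\phi_t(W_t)-a(W_t)|\le3K^{-12}$, and that
\begin{align*}
 |\ip{\phi_t}{\bar x_t}-\ip{\tilde a}{x_t}|
 &\le K^{-20}\|\bar x_t\|_\infty+|\ip{a}{\bar x_t-x_t}|+a(Z_t)\|\bar x_t-x_t\|_\infty\\
 &=O(L^2/K^2)=o(\theta).
\end{align*}
Since $|F_t(v_t)-\ip{\tilde a}{x_t}|\le\theta$, we obtain $\Gamma_t\ge3\theta$. If $v_t$ is faulty, we still have $\Gamma_t\ge-3LK^{17}$. The $v_t$ are distinct, so at most $U/K^{20}$ updates are of this kind. Hence
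\begin{equation}\label{eq:gain}
 \sum_{t=1}^U\Gamma_t\ge2U/K.
\end{equation}

For the upper bound, let $\tau(y)=\max\{t\le U:y\in W_t\}$. Consider vectors indexed by pairs $(y,I)$, where $y$ is a vertex and $I$ is a dyadic interval:
\[
 g(y,I)=\indic[\tau(y)\in I],\qquad
 \psi_t(y,I)=\phi_t(y)\indic[I\in\mathcal D_t],\qquad
 \omega_t=\eta\sum_{i<t}\sigma_i\psi_i.
\]
We have $\|g\|_2^2\le nL$ and, by Lemma~\ref{lem:sampler}(i), $\|\psi_t\|_2^2\le L/C^2$. Since $y\in W_t$ exactly when $\tau(y)\ge t$, we have $\ip{\psi_t}{g}=\phi_t(W_t)$. The definition of $\kappa$ gives $\ip{\psi_t}{\omega_t}=\ip{\phi_t}{\bar x_t}$. Therefore
\[
 \|g-\omega_{t+1}\|_2^2=\|g-\omega_t\|_2^2-2\eta\Gamma_t+\eta^2\|\psi_t\|_2^2.
\]
This identity holds for each execution separately, so it does not matter that $g$ is defined in hindsight. Summing it yields
\[
 \sum_{t=1}^U\Gamma_t\le\frac{nL}{2\eta}+\frac{U\eta L}{2C^2}\le\frac{UL}{K^2},
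\]
which contradicts Eq.~\eqref{eq:gain}.
\end{proof}

\subsection{The number of probes}

If many probes fail to close a cycle, then the earlier samples have avoided the sets from which the later samples are drawn. We show that a few of the later sets already cover much of the mass of most earlier probes. These few sets have a short description, and fresh samples are unlikely to avoid them.

\begin{lemma}[A long search closes a cycle]\label{lem:probes}
The probability that the algorithm completes $K^2U$ probes without finding a cycle is $o(1)$.
\end{lemma}

\begin{proof}
Fix all the $\Lambda_v$ and $\mathcal Y_v$. Suppose probe $j$ is made from $u_j$ in phase $t_j$ and returns $z_j$. Put
\[
 N_j=\{y\in W_{t_j}:a_{u_j}(y)\ge n^{-1/4}\}.
\]
The support of $a_{u_j}$ has at most $n^{1/8}$ vertices. If the estimates are accurate, then $a_{u_j}(N_j)\ge\theta-n^{-1/8}\ge\theta/2$.

Call probe $j$ \emph{clean} if $N_j$ is disjoint from the stack just before the probe. Any other probe finds a cycle with conditional probability at least $n^{-1/4}$. So, except with probability $\exp(-n^{1/4})$, fewer than $\sqrt n$ such probes are completed without finding a cycle. Consider an execution with accurate estimates that completes $K^2U$ probes without a cycle, fewer than $\sqrt n$ of them not clean.

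If $j$ is clean and $i<j$, then $z_i\notin N_j$. Indeed, otherwise $z_i\in W_{t_j}\subseteq W_{t_i}$, so $z_i$ was pushed at probe $i$. By Eq.~\eqref{eq:stack} it is still on the stack at probe $j$, a contradiction.

Build a set $J$ of clean probes by scanning from the last probe to the first. At probe $j$, put
\[
 O_j=\bigcup_{j'\in J,\ j'>j}N_{j'},
\]
and add $j$ to $J$ if it is clean and $a_{u_j}(N_j\setminus O_j)\ge\theta/4$. By Eq.~\eqref{eq:spread}, every addition enlarges the union by at least $(\theta C/4)^2$ vertices. Thus $|J|\le16n/K^{218}\le U$. Each clean probe outside $J$ has $a_{u_j}(O_j)\ge\theta/4$, and there are at least $K^2U/2$ such probes. We conclude that
\begin{equation}\label{eq:avoid}
 z_j\notin O_j\ \text{ for every }j,\qquad\sum_ja_{u_j}(O_j)\ge KU/8.
\end{equation}

Now fix an arbitrary sequence of sets $(O_j)$ in advance. Given the past, $z_j\in O_j$ with probability $a_{u_j}(O_j)$. The partial products of $\indic[z_j\notin O_j]\exp(a_{u_j}(O_j))$, stopped when the algorithm ends, therefore form a supermartingale. Hence Eq.~\eqref{eq:avoid} holds for this sequence with probability at most $e^{-KU/8}$.

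The sequence built from an execution is determined by its history and the at most $U$ triples $(j,u_j,t_j)\in[n]^3$ with $j\in J$. There are thus at most $n^{2U}(n^3+1)^U\le n^{6U}$ possible sequences, and $n^{6U}e^{-KU/8}=o(1)$.
\end{proof}

\subsection{The ranking}

\begin{proof}[Proof of Proposition~\ref{prop:search}]
The cost is given by Eq.~\eqref{eq:batches}. By Lemmas~\ref{lem:updates} and~\ref{lem:probes}, the algorithm aborts with probability $o(1)$. Suppose that it halts in phase $\ell+1$. Define
\[
 f(v)=\begin{cases}
 2t,&v\in W_{t-1}\setminus W_t^-,\\
 2t+1,&v\in W_t^-\setminus W_t,\\
 n,&v\in W_{\ell+1}.
 \end{cases}
\]
Here $2t+1\le2U+1<n$. The value $f(v)$ is determined by $\Lambda_v$ and the stored data. If $f(v)=2t+1$, then $\{y:f(y)\ge f(v)\}=W_t^-$. Thus a vertex violating Eq.~\eqref{eq:ranking} was removed in step~1 or belongs to
\[
 \mathcal E=W_{\ell+1}\cup\bigcup_{t\le\ell+1}\{v\in W_t^-\setminus W_t:a_v(W_t^-)>15\theta\}.
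\]

If the estimates are accurate, then $S\cap\mathcal E=\emptyset$. Indeed, the algorithm halts only when $S\cap W_{\ell+1}$ is empty. A vertex $v\in S\cap(W_t^-\setminus W_t)$ was cleared in some phase $t'\le t$, so $a_v(W_t^-)\le a_v(W_{t'}^-)\le15\theta$. With the $\Lambda_v$ and $\mathcal Y_v$ fixed, each history of length less than $U$ determines one set $\mathcal E$, and $S$ is independent of this family of sets. The probability that $S$ misses a member of the family of size at least $n/K$ is at most $n^{2U}e^{-KU}=o(1)$. So $|\mathcal E|<n/K$ with probability $1-o(1)$.

It remains to count the vertices removed in step~1. At most $U$ of them are update vertices, and by Lemma~\ref{lem:faulty} at most $U$ are faulty. Every other one satisfies $a_v(Z)\ge K^{-12}/2$, where $Z=Z_{\ell+1}$. We have $|Z|\le UbC/M\le2n/K^{15}$. Lemma~\ref{lem:sampler}(ii) gives $\sum_va_v(Z)\le2n/K^{13}$, so there are at most $4n/K$ such vertices.
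\end{proof}

\section{Smaller balls from a ranking}\label{sec:rounding}

The ranking controls pairs of vertices at distance up to $2r=2000s$. We now turn it into labels that are monotone along single edges.

\begin{lemma}[Rounding a ranking]\label{lem:rounding}
Let $f:V\to[n]$, and suppose that all but $o(n)$ vertices $v$ satisfy
\begin{equation}\label{eq:backward}
 |\{y\in B_{2000s}(v):f(y)\ge f(v)\}|\le31D^{1996}.
\end{equation}
There is a randomized rule that either deletes a vertex $v$ or gives it a label $\pi(v)$, and that reads only the distances from $v$ and the values of $f$ on $B_{2000s}(v)$, with the following property. Let $H'$ consist of the edges of $H$ joining undeleted vertices with equal labels. With probability $1-o(1)$, we have $\fvs(H')\ge\fvs(H)-o(n)$, and every ball of radius $1998s$ in $H'$ has at most $D^{1997}$ vertices.
\end{lemma}

\begin{proof}
Let $T$ contain each vertex independently with probability $3\ln n/D^{1997}$. For $1\le j\le n+1$, put
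\[
 \delta_v(j)=\min\{\dist(v,y):y\in T,\ f(y)\ge j\},
\]
with value $\infty$ if there is no such reachable $y$. This is nondecreasing in $j$, and every edge $u\to v$ satisfies $\delta_u(j)\le\delta_v(j)+1$. Put $q=s^{-1/2}$. For each $j\in[n]$, independently draw an integer that equals $k\ge0$ with probability $q(1-q)^k$, and let $\rho_j$ be its minimum with $s-1$.

Each vertex $v$ performs a binary search, starting with the interval $[n]$. Let $j$ be the lower median of the current interval. If
\[
 |\delta_v(j)-1999s|\le\rho_j,
\]
the search \emph{stops} with $\pi(v)=j$, and we call $v$ \emph{borderline} if equality holds. Otherwise the search \emph{moves up} to the part of the interval above $j$ if $\delta_v(j)<1999s$, and \emph{moves down} to the part below $j$ if not. If the interval becomes empty, the search has located a gap between integers $j$ and $j+1$, with $0\le j\le n$, and we set $\pi(v)=j+1/2$. In that case it moved up at $j$ unless $j=0$, and moved down at $j+1$ unless $j=n$.

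Call $v$ \emph{inverted} if some $y\in T\cap B_{2000s}(v)$ has $f(y)\ge f(v)$. Delete all inverted and all borderline vertices. Distances greater than $2000s$ always cause a move down, so the rule reads only the stated information.

\emph{Few vertices are deleted.} A vertex satisfying Eq.~\eqref{eq:backward} is inverted with probability $O(L/D)$. For borderline vertices, fix $T$ and $v$. The direction of a move does not depend on the $\rho_j$. Thus the search follows a fixed sequence of at most $L$ distinct medians until it stops. For every $k\in\{0,1,\ldots,\infty\}$,
\[
 \Pr[\rho_j=k]\le q\Pr[\rho_j\ge k]+(1-q)^{s-1}.
\]
Take $k=|\delta_v(j)-1999s|$, multiply by the probability of reaching $j$, and sum over the sequence. The event of reaching $j$ is independent of $\rho_j$, and the search stops at most once. Hence $v$ is borderline with probability at most $q+L(1-q)^{s-1}$, which is $o(1)$ because $s\ge\gamma\ln n$. By Markov's inequality, $o(n)$ vertices are deleted with probability $1-o(1)$.

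\emph{Labels do not increase along edges.} Let $u\to v$ be an edge with $\pi(u)<\pi(v)$, and let $j$ be the first median at which their searches act differently. There are two cases. If $v$ moves up and $u$ does not, then
\[
 1999s-\rho_j\le\delta_u(j)\le\delta_v(j)+1\le1999s-\rho_j,
\]
so $u$ is borderline. If $v$ stops and $u$ moves down, then
\[
 1999s+\rho_j\ge\delta_v(j)\ge\delta_u(j)-1\ge1999s+\rho_j,
\]
so $v$ is borderline. Therefore the labels are constant on any cycle of $H$ that avoids the deleted vertices, and every such cycle lies in $H'$. This proves $\fvs(H')\ge\fvs(H)-o(n)$.

\emph{Balls are small.} Let $v$ be undeleted and put $j=\lfloor\pi(v)\rfloor$. We claim that
\begin{equation}\label{eq:label}
 f(v)\ge j+1,\qquad\delta_v(j+1)>1998s.
\end{equation}
The first inequality is trivial for $j=0$. Otherwise the search stopped or moved up at $j$, so some $y\in T\cap B_{2000s}(v)$ has $f(y)\ge j$. Since $v$ is not inverted, $f(v)>f(y)$. For the second inequality, either the search stopped at $j$ and $\delta_v(j+1)\ge\delta_v(j)>1998s$, or it moved down at $j+1$, or $j=n$ and $\delta_v(j+1)=\infty$.

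Deleted vertices are isolated in $H'$. Let $u$ be undeleted, with $j=\lfloor\pi(u)\rfloor$. All vertices reachable from $u$ in $H'$ have its label. By the first part of Eq.~\eqref{eq:label}, the ball of radius $1998s$ around $u$ in $H'$ is contained in
\[
 \{y\in B_{1998s}(u):f(y)\ge j+1\}.
\]
By the second part, this set is disjoint from $T$. There are at most $n^2$ nonempty sets of this form, and they are defined independently of $T$. Each one with more than $D^{1997}$ vertices misses $T$ with probability at most $n^{-3}$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
Construct $X$ and run the algorithm of Proposition~\ref{prop:search}. Together they use $O(nL/K^2)+O(C)\cdot O(n/(KC))=O(n/K)$ ball queries, and hence $O(nD^3/K)=O(n/D)$ queries to $G$.

Suppose that a ranking $f$ is produced. Change its value to $1$ on $X$. Let $v\notin X$ satisfy Eq.~\eqref{eq:ranking}. No vertex of $X$ now has rank at least $f(v)$, so Lemma~\ref{lem:sampler}(iii) gives
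\[
 |\{y\in B_{2r}(v):f(y)\ge f(v)\}|\le2R^2\cdot15\theta+R^2/K=31D^{1996}.
\]
Thus Lemma~\ref{lem:rounding} applies and defines $H'$.

To answer a ball query of radius $1998s$ at $u$ in $H'$, explore $B_{4000s}(u)$ in $H$ and evaluate $f$ on it. This determines the deletions and labels on $B_{1998s}(u)$, and therefore the required ball and its shortest paths. At most $D^{4000}$ vertices are explored, each at a cost of $O(mC)=O(D^{680})$ ball queries to $H$. The total is $O(D^{4683})\le(D^{1997})^3$ queries to $G$.
\end{proof}

\section{Combining the rounds and proving soundness}\label{sec:combine}

The rounds continue until the growth rate is small enough for the next lemma.

\begin{lemma}[Cycles inside slowly growing balls]\label{lem:slow}
Suppose that $\fvs(H)\ge\eps n/2$ and that every ball of radius $s$ in $H$ has at most $D\le(1+\eps/4)^s$ vertices. Then, for at least $\eps n/(4D)$ vertices $v$, the subgraph induced by $B_s(v)$ contains a directed cycle.
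\end{lemma}

\begin{proof}
While vertices remain, choose a remaining vertex $v$ as a center, and write $B'_j$ for its ball of radius $j$ in the remaining digraph. Some $0\le j<s$ has $|B'_{j+1}|\le(1+\eps/4)|B'_j|$, since otherwise $|B'_s|>D$. Declare $B'_j$ a \emph{piece} and $B'_{j+1}\setminus B'_j$ its \emph{boundary}, and remove both. The pieces are disjoint, so the boundaries contain at most $\eps n/4$ vertices in total.

A cycle that avoids all boundaries cannot leave the earliest piece that it meets. The boundaries and the pieces containing a cycle therefore meet every cycle of $H$. It follows that those pieces contain at least $\eps n/4$ vertices. Each has at most $D$ vertices and lies in the ball of radius $s$ around its own center.
\end{proof}

\subsection{Completeness, soundness, and query complexity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n$ below a constant depending on $d$ and $\eps$, read the entire input. Otherwise put
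\[
 \chi=\frac{8\ln(d+1)}\eps,\qquad k=\lceil1998\ln\chi\rceil,\qquad
 c_0=\frac1{10\cdot1997^k}.
\]
Since $\chi>5$ and $1998\ln1997<15200$, we have $c_0\ge\chi^{-16000}$. Define
\[
 s_0=\left\lfloor\frac{c_0\ln n}{\ln(d+1)}\right\rfloor,\qquad D_0=(d+1)^{s_0},\qquad
 s_i=1998^is_0,\qquad D_i=D_0^{1997^i}.
\]
Then $n^{c_0}/(d+1)\le D_0\le n^{c_0}$ and $D_k\le n^{1/10}$. For $i<k$ we have $D_i\le n^{1/19970}$, so $(s_i,D_i)$ satisfies Eq.~\eqref{eq:range} for some $\gamma=\gamma(d,\eps)>0$. Breadth-first search gives an $(s_0,D_0)$-oracle for $H_0=G$.

The tester applies Proposition~\ref{prop:round} $k$ times with independent randomness, obtaining oracles for $H_1,\ldots,H_k$. It then chooses $\lceil12D_k/\eps\rceil$ uniform vertices and inspects the subgraphs of $H_k$ induced by their balls of radius $s_k$. It outputs the first cycle found at any stage. It accepts if it finds none, if a round aborts, or if an oracle exceeds its size or query bound.

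Every edge that the tester uses is an edge of $G$, so an acyclic input is always accepted. Now suppose that $\fvs(G)\ge\eps n$. The number of rounds does not depend on $n$. With probability $1-o(1)$, therefore, some round finds a cycle or we obtain an $(s_k,D_k)$-oracle for $H_k$ with $\fvs(H_k)\ge\eps n/2$. In the latter case,
\[
 \frac{\ln D_k}{s_k}=\left(\frac{1997}{1998}\right)^k\ln(d+1)
 \le\frac\eps8\le\ln(1+\eps/4).
\]
By Lemma~\ref{lem:slow}, the last stage finds a cycle except with probability $e^{-3}$. The overall success probability exceeds $2/3$.

The rounds make $O(kn/D_0)=O_{d,\eps}(n^{1-c_0})$ queries. The last stage makes $O(D_k^2/\eps)$ ball queries, and so $O(D_k^5/\eps)=O(\sqrt n/\eps)$ queries to $G$. This proves the theorem with $A=16000$.
\end{proof}

\section{Limitations and open questions}\label{sec:open}

Theorem~\ref{thm:main} settles whether acyclicity can be tested with sublinearly many queries, but it does not determine the best exponent for given $d$ and $\eps$. Our saving is polynomial in $\eps/\ln(d+1)$, with a very large degree. Much of this loss comes from generous parameter choices in Section~\ref{sec:search}. A further loss comes from nesting the oracles, since each round multiplies the exponent of the oracle cost by a constant. It would be interesting to know the true dependence, and how much queries to in-neighbors improve it.

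We have bounded only the number of queries. A direct implementation takes polynomial time, and we have not tried to maintain the predictions in sublinear time. Finally, the proof uses the outdegree bound both for the initial growth rate and to pass from edge deletions to vertex deletions. It leaves open the case of unbounded outdegrees, with distance measured as a fraction of the edges.

\end{document}
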